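\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[hmargin=3cm,vmargin=3.5cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\pr}{\partial}
\newcommand{\nab}{\nabla}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
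\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title{Global Patch Solutions of Active Scalar Equations\\ with Nonlocal Constitutive Laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Cauchy problem for $\pr_t\theta+\nab\cdot(\theta u)=0$ on $\T^d$ and $\R^d$, where the incompressible velocity $u=T[\theta]$ is given by a Fourier multiplier of order zero. In two dimensions we prove that, for every multiplier which is not odd, every measurable set of finite measure is the initial state of a global weak solution which is the indicator function of a set at almost every time. These solutions are renormalized and conserve every $L^p$ norm. Unless the datum is constant there are infinitely many of them, and they separate immediately. The same holds in higher dimensions under the spanning condition of Isett and Vicol. The multiplier need not be rational, so the equation may have no localized waves. We replace such waves by a fixed point argument, based on a partial regularity theorem for a flux-limited diffusion.
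\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper treats the Cauchy problem, with rough data and for all time, for the inviscid {\em active scalar equation}
\begin{equation}\label{eq:AS}
\pr_t\theta+\nab\cdot(\theta u)=0,\qquad u=T[\theta],\qquad \theta(0)=\theta_0 .
\end{equation}
The spatial domain $\D$ is either $\T^d=(\R/2\pi\Z)^d$ or $\R^d$, with $d\ge2$. The operator $T$ is a Fourier multiplier whose symbol $m:\R^d\setminus\{0\}\to\mathbb C^d$ is smooth and satisfies
\[
m(r\xi)=m(\xi)\ \ (r>0),\qquad m(-\xi)=\overline{m(\xi)},\qquad \xi\cdot m(\xi)=0 .
\]
On the torus we set $m(0)=0$. The even part of $m$ is its real part, and our only further hypothesis is that
\begin{equation}\label{eq:span}
\text{the vectors }\Re m(\xi),\ \xi\neq0,\text{ span }\R^d .
\end{equation}
This condition was introduced by Isett and Vicol \cite{IV}. When $d=2$ it says exactly that $m$ is not odd. Three examples should be kept in mind.
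\begin{enumerate}
\item The {\em surface quasi-geostrophic} (SQG) symbol $i\xi^\perp/|\xi|$ is odd, so it is excluded.
\item The {\em incompressible porous media} (IPM) symbol $\xi_d\,\xi/|\xi|^2-e_d$ satisfies \eqref{eq:span} in every dimension. With two-valued data, \eqref{eq:AS} is then the Muskat problem for equal viscosities. This symbol is rational, because Darcy's law is a differential equation.
\item Every perturbation of the SQG symbol with a nonzero even part satisfies \eqref{eq:span}. Such a symbol is not rational, and neither is a typical even symbol.
\end{enumerate}

By a {\em weak solution} we mean a function $\theta\in L^\infty_t(L^1_x\cap L^\infty_x)$, weakly continuous in time with values in $L^2$, which satisfies \eqref{eq:AS} in the sense of distributions. It is {\em renormalized} if $\pr_t f(\theta)+\nab\cdot(f(\theta)u)=0$ for every continuous $f$. This property of classical solutions is what gives the conservation of the $L^p$ norms.

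For odd multipliers the nonlinearity is weakly continuous on solutions, and global weak solutions can be obtained by compactness; see Resnick \cite{Res} and \cite[Theorem 1.3]{IV}. Under \eqref{eq:span} weak continuity fails completely, since every smooth compactly supported function of zero spatial mean is a weak limit of solutions \cite{IV}. This flexibility was first found for bounded solutions by C\'ordoba, Faraco and Gancedo \cite{CFG} and by Shvydkoy \cite{Shv}, following De Lellis and Sz\'ekelyhidi \cite{DS}. For even multipliers in two and three dimensions, Zhao \cite{Zhao} has since treated it up to the Onsager exponent. Isett and Vicol also obtained global weak solutions from smooth periodic data, but these solutions become constant in finite time and so lose the conservation laws. They left the nonperiodic case open.

The published results on discontinuous data known to us all concern Darcy's law. A smooth interface in the stable regime evolves classically for a short time \cite{CG}, but it may overturn \cite{CCFGL}. For a flat unstable interface, Otto \cite{Otto} derived a coarse-grained evolution and Sz\'ekelyhidi \cite{Sz} constructed mixing solutions. Curved interfaces were reached by Castro, C\'ordoba and Faraco \cite{CCF}, with further developments in \cite{FS,NS,CFM,CFGe}; see also \cite{LM} for unequal viscosities. The constructions for curved interfaces are local in time and require several derivatives of the interface. They also rely on the differential form of Darcy's law.

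Our first main result requires no regularity of the initial set and no structure of the multiplier beyond \eqref{eq:span}.

\begin{thm}[Global Patch Solutions]\label{thm:main}
Assume \eqref{eq:span}, and let $E\subset\D$ be a measurable set of finite measure. Then \eqref{eq:AS} has a weak solution on $[0,\infty)\times\D$ with $\theta_0=1_E$ such that, for almost every $t$,
\[
\theta(t)=1_{E_t}\quad\text{for a set $E_t$ with }|E_t|=|E| .
\]
This solution is renormalized. It is strongly continuous in $L^p$, $1\le p<\infty$, at $t=0$ and at almost every $t>0$.
\end{thm}

The conservation laws do not select a solution, however smooth the boundary of $E$ may be.

\begin{thm}[Instantaneous Nonuniqueness]\label{thm:nonunique}
In Theorem~\ref{thm:main}, suppose that $1_E$ is not constant. Then for every $\delta>0$ there are infinitely many such solutions whose restrictions to $(0,\delta)\times\D$ are distinct.
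\end{thm}

The proof applies to every integrable datum with values in $[0,1]$, which gives the following consequence.

\begin{cor}[Bounded Data]\label{cor:bounded}
Assume \eqref{eq:span}. Let $\theta_0\in L^\infty(\T^d)$, or let $\theta_0\in L^1\cap L^\infty(\R^d)$ be nonnegative. Then \eqref{eq:AS} has a global weak solution with $\operatorname{ess\,inf}\theta_0\le\theta\le\operatorname{ess\,sup}\theta_0$.
\end{cor}

The solutions in Corollary~\ref{cor:bounded} take two values for almost every $t>0$. Unless $\theta_0$ is itself two-valued, they attain the datum only weakly. We do not prove that a general bounded datum has a solution conserving its $L^p$ norms.

\begin{rem}[Absence of Localized Waves]\label{rem:local}
Suppose that $0\ne\Theta\in L^2(\R^d)$, and that both $\Theta$ and $T\Theta$ have compact support. Their Fourier transforms are entire, and $\widehat{T\Theta}(r\xi)=m(\xi)\hat\Theta(r\xi)$ for $r>0$. Comparing the lowest powers of $r$ shows that $m$ is a quotient of homogeneous polynomials of equal degree. Thus, for every other multiplier, a change of $\theta$ inside a bounded region always changes the velocity outside it.
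\end{rem}

\subsection{Difficulties and new ideas}

Convex integration requires a subsolution which is strict and continuous on an open set, the mixing zone, and which is an exact solution elsewhere. There are two obstacles.

The first is to find such a subsolution for an arbitrary set $E$, when there is no interface on which to base an ansatz. We obtain it by solving a conservation law of the type considered in \cite{Otto,Sz}, supplemented with a flux-limited diffusion in the spirit of \cite{Ros}. The diffusion is weak enough to be produced by fine-scale mixing, and strong enough to give compactness. It also makes the solution regular near almost every point where both phases are present. The proof of this last fact uses De Giorgi's iteration, as adapted to the total variation flow in \cite{DGK} and to rough drifts in \cite{CV}, together with an improvement of flatness in the manner of Savin \cite{Sav}.

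The second obstacle is the one described in Remark~\ref{rem:local}. In \cite{Shv,IV} the nonlocal errors are absorbed at later stages, because the construction has room to act on the whole torus. Here it has no room outside the mixing zone. A small error in the velocity moves the pure phases, and no stability estimate is available to control the effect. We therefore allow the subsolution to have an extra drift $b$, and we perform convex integration {\em simultaneously and continuously} over the compact set of all such subsolutions. The total nonlocal error is then a continuous function of the subsolution, and Schauder's theorem lets us arrange that it cancels $b$. Parametric constructions are classical in Gromov's theory \cite{Gro}, and the combination of continuous selections with a fixed point theorem goes back to Antosiewicz and Cellina \cite{AC} for ordinary differential inclusions.

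\subsection{Outline of the Paper}

Section~\ref{sec:outline} introduces the relaxed equation, and Section~\ref{sec:mainlemma} states the Main Lemma. Sections~\ref{sec:approx}--\ref{sec:zone} construct the subsolutions and prove their partial regularity. Section~\ref{sec:construction} contains the convex integration and completes the proof of the Main Lemma. The results stated above are deduced in Section~\ref{sec:proof}, and Section~\ref{sec:conclusion} lists some remaining questions.

\subsection{Notation}

We write $\Omega=(0,1)\times\D$ and $y=(t,x)$, and $\nab$ denotes the spatial gradient. Cylinders centered at $y_0=(t_0,x_0)$ are denoted by
\[
Q(R,\tau)=(t_0-\tau,t_0+\tau)\times B_R(x_0),\qquad Q_R=Q(R,R^2).
\]
H\"older norms on space-time sets refer to the Euclidean distance.

\section{Basic Technical Outline}\label{sec:outline}

\subsection{The relaxed constraint}

Consider a fine laminate of the values $0$ and $1$, with normal $\xi$ and mean $\rho$. Its variance is
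\[
g(\rho)=\rho(1-\rho),
\]
and its mean flux exceeds the product of the mean density and the mean velocity by $g(\rho)\Re m(\xi)$. This motivates the following definitions, which for IPM describe a subset of the relaxation computed in \cite{Sz}.

The image of $\Re m$ lies in no affine hyperplane $\{w\cdot\nu=c\}$. Indeed, the choice $\xi=\nu$ would give $c=0$, contrary to \eqref{eq:span}. Rational directions are dense, so we can fix $\xi_0,\dots,\xi_d\in\Z^d\setminus\{0\}$ such that, writing
\[
m(\xi_j)=w_j+iw_j',\qquad w_j,w_j'\in\R^d,
\]
the points $w_0,\dots,w_d$ are affinely independent. Let $K$ be the open simplex with these vertices. The set of strict states, consisting of a density, a velocity and a flux, is the open set
\[
\cO=\{(\rho,u,J):\ 0<\rho<1,\ \ J-\rho u\in g(\rho)K\}.
\]

\subsection{The choice of flux}

Fix $\bar w\in K$ and $0<c_0\le1$ such that the closed ball of radius $c_0$ about $\bar w$ lies in $K$. Put $\Sigma(p)=p/\sqrt{1+|p|^2}$. Our subsolutions are limits, as $\ep\to0$, of solutions to
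\begin{equation}\label{eq:par}
\pr_t\rho+v\cdot\nab\rho+\nab\cdot\big[g(\rho)\big(\bar w-c_0\Sigma(\nab\rho)\big)\big]=\ep\Delta\rho,
\qquad \nab\cdot v=0,\quad 0<\ep\le1 .
\end{equation}
The expression in brackets belongs to $g(\rho)K$ whatever the size of $\nab\rho$.

We record the properties of $\Sigma$ that will be used. We have $|\Sigma|\le1$ and $\Sigma(p)\cdot p\ge\max(0,|p|-1)$. If $|q|\le\La$ and $A=\Sigma(q+p)-\Sigma(q)$, then
\begin{equation}\label{eq:Sigma}
|A|^2\le A\cdot p,\qquad A\cdot p\ge c_\La\min(|p|^2,|p|),\qquad |A-D\Sigma(q)p|\le C\min(|p|^2,|p|).
\end{equation}
To see this, write $A=\int_0^1D\Sigma(q+sp)p\,ds$, and use that $D\Sigma$ is symmetric and Lipschitz with $0<D\Sigma\le I$. For the second inequality, keep only the part of the integral where $s|p|\le1$.

\subsection{The nonlocal error}

We will add waves $\Theta$ to the density and compactly supported, divergence free waves $U$ to the velocity. By Remark~\ref{rem:local}, we cannot expect $U=T\Theta$. The difference $T\Theta-U$ will, however, be small in $C^{1/2}$. Suppose that the subsolution has velocity $T\rho+b$, and let $\beta$ be the sum of all these differences. The construction then yields a patch transported by $T\theta+b-\beta$, and it remains to solve $b=\beta$.

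\section{The Main Lemma}\label{sec:mainlemma}

Fix $\theta_0\in L^1(\D)$ with $0\le\theta_0\le1$, and assume that $\theta_0$ is neither identically $0$ nor identically $1$. Let $H=L^2(\Omega,\omega\,dy)$, where $\omega=1$ on $\T^d$ and $\omega=e^{-|x|}$ on $\R^d$. Define
\begin{align*}
\cA&=\Big\{\rho\in H:\ 0\le\rho\le1,\ \ \int\rho(t)\,dx\le\int\theta_0\,dx\ \text{ for a.e. }t\Big\},\\
\cB&=\big\{b:\overline\Omega\to\R^d:\ \nab\cdot b=0,\ \ \|b\|_{C^{1/2}(\overline\Omega)}\le1\big\},
\end{align*}
and give $X=\cA\times\cB$ the metric induced by $H$. Both sets are closed and convex, and $\cB$ is compact. Convergence in $\cA$ is the same as convergence in $L^1_{loc}(\overline\Omega)$, and convergence in $\cB$ is locally uniform convergence.

The operator $T$ is bounded on $L^p$ for $1<p<\infty$. Away from the origin its kernel is smooth and of size $O(|x|^{-d})$. Splitting $\rho$ into a near part and a far part, we obtain for $1<p<\infty$
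\begin{equation}\label{eq:T}
\sup_{\rho\in\cA}\|T\rho\|_{L^\infty_tL^p_x}<\infty,\qquad T:\cA\to L^p_{loc}(\overline\Omega)\ \text{ is continuous}.
\end{equation}

We say that $\pr_t\rho+\nab\cdot J=0$ holds {\em with datum $\theta_0$} if
\[
\int_\Omega(\rho\,\pr_t\phi+J\cdot\nab\phi)\,dy+\int\theta_0\,\phi(0)\,dx=0\qquad\text{for all }\phi\in C_c^\infty([0,1)\times\D).
\]
When $\rho\in\cA$ and $J\in L^\infty_tL^2_{loc}$, such a $\rho$ has a representative which is weakly continuous in $L^2$ on $[0,1]$, with $\rho(0)=\theta_0$. We always use this representative.

For $z=(\rho,b)\in X$, let $v_n[z]$ be the space-time mollification at scale $1/n$ of $T\rho+b$, extended by zero for $t\notin(0,1)$.

\begin{defn}
Let $Z_n$ be the set of $z=(\rho,b)\in X$ such that $\rho$ is the solution, given by Lemma~\ref{lem:solve} below, of \eqref{eq:par} with
\begin{equation}\label{eq:choice}
\ep=1/n,\qquad v=v_n[z],\qquad \rho(0)=e^{\Delta/n}\theta_0 .
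\end{equation}
An {\em approximating sequence} is a sequence $z_n\in Z_n$, with $n$ ranging over an infinite set of integers. Let $Z\subset X$ be the set of limits of convergent approximating sequences.
\end{defn}

\begin{lem}[The Main Lemma]\label{lem:main}
Let $\cC\subset H$ be compact. There is a continuous map $\beta:Z\to\cB$ with the following property. For every $z=(\rho,b)\in Z$ there exists $\theta\in\cA$, with $\theta\in\{0,1\}$ almost everywhere, such that
\begin{equation}\label{eq:mainlemma}
\pr_t\theta+\nab\cdot\big[\theta\,\big(T\theta+b-\beta(z)\big)\big]=0
\end{equation}
holds with datum $\theta_0$, and $|\langle\theta-\rho,f\rangle_H|\le1$ for all $f\in\cC$.
\end{lem}

No uniqueness or continuous dependence is asserted for the limits of \eqref{eq:par}. The continuity in the lemma is with respect to the whole pair $(\rho,b)$.

\section{The Approximate Solutions}\label{sec:approx}

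\begin{lem}\label{lem:solve}
For every $z\in X$ and $n\ge1$, the problem \eqref{eq:par}, \eqref{eq:choice} has a unique solution $S_n(z)$ with values in $(0,1)$ whose derivatives $\pr_t\rho,\nab\rho,\nab^2\rho$ are bounded and continuous. The map $S_n:X\to\cA$ is continuous and has precompact image.
\end{lem}

\begin{proof}
Modify $g$ outside $[0,1]$ so that it is smooth, compactly supported and at least $-\ep/2$. The equation becomes $\pr_t\rho+v\cdot\nab\rho=\nab\cdot\mathbf a(\rho,\nab\rho)$, where $\mathbf a$ is smooth and
\[
\tfrac\ep2I\le D_p\mathbf a\le CI,\qquad |\mathbf a|+|\pr_\rho\mathbf a|\le C(1+|p|).
\]
The drift and the datum are smooth, and their derivatives have bounds depending on $n$ but not on $z$. By the classical theory of quasilinear equations \cite[Chapter V, Theorem 8.1]{LSU}, there is a unique solution in the stated class, and it is bounded in a parabolic $C^{2,\alpha}$ norm independently of $z$. In nondivergence form the equation has bounded coefficients and no zeroth order term. Since $0<\rho(0)<1$, the strong maximum principle gives $0<\rho<1$.

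The equation also reads $\pr_t\rho+\nab\cdot(\rho V)=\ep\Delta\rho$ with $V$ bounded. Hence $\int\rho(t)\le\int\theta_0$. On $\R^d$ this follows by testing with $\exp(-\sqrt{1+|x|^2}/R)$ and letting $R\to\infty$. Precompactness follows from the Arzel\`a--Ascoli theorem. Continuity follows from precompactness, \eqref{eq:T} and uniqueness.
\end{proof}

\begin{prop}[Compactness]\label{prop:compact}
Every approximating sequence has a convergent subsequence, and $Z$ is nonempty and compact. Let $z=(\rho,b)\in Z$ and $u=T\rho+b$. Then:
\begin{enumerate}
\item We have $\rho\in L^1(0,1;BV_{loc})$. There is a field $F$ with $|F|\le Cg(\rho)$ such that $\pr_t\rho+\nab\cdot(\rho u+F)=0$ holds with datum $\theta_0$. It is the weak-$*$ limit of $g(\rho_n)(\bar w-c_0\Sigma(\nab\rho_n))$ along an approximating sequence converging to $z$.
\item If $\rho\in\{0,1\}$ almost everywhere in $(0,\delta)\times\D$ for some $\delta>0$, then $\bar w\cdot\nab\theta_0\ge0$ as a distribution.
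\end{enumerate}
\end{prop}

\begin{proof}
Let $e(s)=s\log s+(1-s)\log(1-s)$, so that $e''=1/g$. The functions $e$ and $ge'$ are continuous on $[0,1]$ and vanish at both endpoints. Multiplying \eqref{eq:par} by $e'(\rho)$ gives
\begin{equation}\label{eq:entropy}
\begin{split}
c_0\Sigma(\nab\rho)\cdot\nab\rho+\ep e''|\nab\rho|^2
={}&\bar w\cdot\nab\rho-\pr_te+\ep\Delta e\\
&-\nab\cdot\big[ev+ge'\big(\bar w-c_0\Sigma(\nab\rho)\big)\big].
\end{split}
\end{equation}
Integrate this identity against a cutoff in $x$. Along any approximating sequence, \eqref{eq:T} bounds the right side, so $\nab\rho_n$ is bounded in $L^1(0,1;L^1_{loc})$. By the equation, $\pr_t\rho_n$ is bounded in $L^\infty_tH^{-2}_{loc}$. The Aubin--Lions lemma \cite{Sim} now gives a subsequence converging in $\cA$, and $\cB$ is compact.

A diagonal argument shows that $Z$ is compact. It is nonempty because $\rho\mapsto S_n(\rho,0)$ has a fixed point for each $n$, by Schauder's theorem.

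If $z_n\to z$, then $v_n[z_n]\to u$ in $L^p_{loc}$ for all $p<\infty$, by \eqref{eq:T}. We may therefore pass to the limit in the equation, which proves the first assertion. Under the hypothesis of the second assertion, $e(\rho_n)$ and $(ge')(\rho_n)$ tend to zero in $L^p_{loc}$ for $t<\delta$. The left side of \eqref{eq:entropy} is nonnegative, so $\bar w\cdot\nab\rho\ge0$ for $0<t<\delta$. Now let $t\to0$.
\end{proof}

\section{Basic Estimates for the Parabolic Equation}\label{sec:estimates}

In this section $\rho$ is any classical solution of \eqref{eq:par} on a cylinder, with $0<\rho<1$. Constants may depend on $d,\bar w,c_0$ and on the parameter $\La\ge4$. They never depend on $\ep$.

We compare $\rho$ with an affine function $\ell=\ell(x)$. If the deviation has size $h$ on a ball of radius $R$, the natural time scale is $R^2$ when $h\le R$. When $h\ge R$ the flux saturates, and the time scale is $Rh$. The following definition covers both regimes.

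\begin{defn}\label{def:adm}
Let $0<R,h\le1$, $Q=Q(R,\tau)$ and $V=1+(\fint_Q|v|^{4d})^{1/4d}$. The triple $(\ell,Q,h)$ is {\em $\La$-admissible} if
\begin{gather}
|\rho-\ell|\le h\quad\text{and}\quad 2/\La\le\ell\le1-2/\La\quad\text{on }Q,\qquad|\nab\ell|\le\La,\label{eq:adm1}\\
\La^{-1}\le\frac{\tau}{R(R+h)}\le\La,\qquad \ep h\le\La R,\qquad (R+h)V\le\La,\qquad\tau V|\nab\ell|\le\La h .\label{eq:adm2}
\end{gather}
\end{defn}

Write $f=\rho-\ell$, $q=\nab\ell$, $A=\Sigma(\nab\rho)-\Sigma(q)$ and $\tilde w=\bar w-c_0\Sigma(q)$. Then \eqref{eq:par} becomes
\begin{equation}\label{eq:f}
\pr_tf+\big(v+g'(\rho)\tilde w\big)\cdot(\nab f+q)=\nab\cdot\big(c_0g(\rho)A+\ep\nab f\big).
\end{equation}

\begin{lem}[Energy Estimate]\label{lem:energy}
Let $(\ell,Q,h)$ be $\La$-admissible, let $|k|\le\min(h,1/\La)$, and set
\[
\delta=1/(2\La),\qquad\varphi=\min\big((f-k)_+,\delta\big).
\]
Let $\zeta\in C_c^\infty(Q;[0,1])$ satisfy $R|\nab\zeta|+R^2|\nab^2\zeta|+\tau|\pr_t\zeta|\le L$, where $L\ge1$. Then, with $Y=|\{f>k\}\cap\supp\zeta|/|Q|$,
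\[
\sup_t\int\zeta^2\varphi^2\,dx+\int_{\{k<f<k+\delta\}}\zeta^2A\cdot\nab f\,dy\le CL^2\,\frac{h^2}{\tau}\,|Q|\,Y^{1-\frac1{4d}} .
\]
\end{lem}

\begin{proof}
Regard $\varphi$ as a function of $f$, and put $\Phi=\int_k^f\varphi(s)\,ds$ and $\Psi=\int_k^fs\varphi(s)\,ds$. These functions vanish where $f\le k$, and
\[
\varphi\le2h,\qquad\varphi^2/2\le\Phi\le2h^2,\qquad|\Psi|\le2h^2 .
\]
Multiply \eqref{eq:f} by $\zeta^2\varphi$ and integrate by parts, using
\[
\varphi\,v\cdot\nab f=\nab\cdot(\Phi v),\qquad g'(\rho)\varphi\nab f=(1-2\ell)\nab\Phi-2\nab\Psi,\qquad\varphi\Delta f\le\Delta\Phi .
\]
We obtain
\begin{equation}\label{eq:energy}
\begin{split}
\frac d{dt}\int\zeta^2\Phi+c_0\int_{\{k<f<k+\delta\}}g\,\zeta^2A\cdot\nab f
\le{}&2c_0\int g\,\zeta\varphi|A||\nab\zeta|\\
&+CL^2\int_{\{f>k\}\cap\supp\zeta}\mathcal E,
\end{split}
\end{equation}
where
\[
\mathcal E=\frac{h^2}{\tau}+\frac{h^2(1+|v|)}{R}+h|q|(1+|v|)+\frac{\ep h^2}{R^2}.
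\]
By \eqref{eq:adm2} we have $\mathcal E\le Ch^2\tau^{-1}(1+(1+|v|)/V)$. H\"older's inequality then bounds the time integral of the last term in \eqref{eq:energy} as required.

For the remaining term we distinguish two cases. If $h<\delta R/2$, then $f<k+\delta$ throughout $Q$. By Young's inequality and $|A|^2\le A\cdot\nab f$, the term is at most half of the dissipation, plus an integrand of size $CL^2h^2/R^2\le CL^2h^2/\tau$ on $\{f>k\}\cap\supp\zeta$. If $h\ge\delta R/2$, we use $|A|\le2$, and the integrand is at most $CLh/R\le CLh^2/\tau$.

Finally, on $\{k<f<k+\delta\}$ we have $\delta\le\rho\le1-\delta$, so $g(\rho)$ is bounded below there. Integrating \eqref{eq:energy} in time completes the proof.
\end{proof}

\begin{lem}[From Measure to Supremum]\label{lem:DG}
Given $\La$ and $0<\gamma\le1/2$, there is $\eta>0$ with the following property. Suppose that $(\ell,Q(R,\tau),h)$ is $\La$-admissible, that $2\gamma h\le1/\La$, and that
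\[
|\{|\rho-\ell|>\gamma h\}\cap Q(R,\tau)|\le\eta\,|Q(R,\tau)| .
\]
Then $|\rho-\ell|\le2\gamma h$ on $Q(R/2,\tau/2)$.
\end{lem}

\begin{proof}
Let $k_j=(2-2^{-j})\gamma h$, $\sigma_j=\frac12+2^{-j-1}$ and $Q^j=Q(\sigma_jR,\sigma_j\tau)$. Put $Y_j=|\{f>k_j\}\cap Q^j|/|Q^0|$. Apply Lemma~\ref{lem:energy} with $k=k_j$ and with $\zeta$ supported in $Q^j$ and equal to $1$ on $Q^{j+1}$, so that $L\le C4^j$.

The second inequality in \eqref{eq:Sigma} implies
\[
|\nab f|\le\frac hR+C\,\frac{R+h}{h}\,A\cdot\nab f .
\]
Hence, after rescaling $Q^0$ to $Q_1$, the function $\psi=\zeta^2\varphi/h$ satisfies
\[
\sup_t\int\psi^2\,dx+\int|\nab\psi|\,dy\le C16^j\,Y_j^{1-\frac1{4d}} .
\]
The H\"older and Sobolev inequalities give
\[
\int\psi^{1+2/d}\,dy\le C\Big(\sup_t\int\psi^2\,dx\Big)^{1/d}\int|\nab\psi|\,dy .
\]
On $\{f>k_{j+1}\}\cap Q^{j+1}$ we have $\psi\ge\min(\gamma2^{-j-1},\delta)$. It follows that
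\[
Y_{j+1}\le C_\gamma^{\,j+1}\,Y_j^{(1-\frac1{4d})(1+\frac1d)} .
\]
The exponent exceeds $1$, so $Y_j\to0$ if $Y_0\le\eta$ is small enough. This proves the upper bound for $f$. The lower bound follows because $1-\rho$ solves \eqref{eq:par} with $-\bar w$ in place of $\bar w$.
\end{proof}

\begin{lem}[Improvement of Flatness]\label{lem:flat}
Given $\La$, there are $\vartheta\in(0,1/4]$, $\delta_0>0$ and $C_0$ such that the following holds. Suppose that
\[
\sup_t\|v(t)\|_{L^{4d}(B_R)}\le\La,\qquad|\nab\ell|\le\La,\qquad1/\La\le\ell(x_0)\le1-1/\La,
\]
and that $|\rho-\ell|\le h$ on $Q_R$, where $R^{3/2}\le h\le\delta_0R$. Then there is an affine function $\ell'$ with
\[
|\rho-\ell'|\le\vartheta^{3/2}h\ \text{ on }Q_{\vartheta R},\qquad|\ell'(x_0)-\ell(x_0)|+R|\nab\ell'-\nab\ell|\le C_0h .
\]
\end{lem}

\begin{proof}
Consider the constant coefficient equations
\begin{equation}\label{eq:heat}
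\pr_tf=\nab\cdot\big[\big(c_0g(a)D\Sigma(q)+\ep I\big)\nab f\big],
\end{equation}
where $|q|\le\La$, $1/\La\le a\le1-1/\La$ and $0\le\ep\le1$. They are uniformly parabolic. Hence there is $C_0$ such that every distributional solution with $|f|\le1$ on $Q_1$ is smooth and satisfies, with $\ell_f=f(0)+\nab f(0)\cdot x$,
\[
|f(0)|+|\nab f(0)|\le C_0,\qquad|f-\ell_f|\le C_0r^2\ \text{ on }Q_r\quad(r\le1/2).
\]
Fix $\vartheta\le1/4$ with $C_0(2\vartheta)^2\le\vartheta^{3/2}/4$.

Suppose that no $\delta_0$ works. Then there are counterexamples, centered at the origin, with $\kappa_i=h_i/R_i\to0$. We have $R_i\le\kappa_i^2\to0$ and $V_i\le CR_i^{-1/4}$, so
\begin{equation}\label{eq:smalldrift}
R_iV_i\to0,\qquad R_i^2V_i/h_i\le CR_i^{1/4}\to0 .
\end{equation}
In particular, $(\ell_i,Q_{R_i},h_i)$ is $4\La$-admissible for large $i$. On $Q_1$ define
\[
f_i(t,x)=\frac{(\rho_i-\ell_i)(R_i^2t,R_ix)}{h_i},\qquad A_i=\frac{\Sigma(q_i+\kappa_i\nab f_i)-\Sigma(q_i)}{\kappa_i}.
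\]
Lemma~\ref{lem:energy}, with $k=-h_i$, bounds $A_i\cdot\nab f_i$ in $L^1_{loc}(Q_1)$. By \eqref{eq:Sigma}, the same is true of
\[
|A_i|^2+\min\big(|\nab f_i|^2,\ |\nab f_i|/\kappa_i\big).
\]
Thus $\nab f_i$ is bounded in $L^1_{loc}$. By the last inequality in \eqref{eq:Sigma}, we also have $A_i-D\Sigma(q_i)\nab f_i\to0$ in $L^1_{loc}$.

With the coefficients evaluated at $(R_i^2t,R_ix)$, equation \eqref{eq:f} reads
\begin{align*}
\pr_tf_i-\nab\cdot\big(c_0g(\rho_i)A_i+\ep_i\nab f_i\big)={}&-R_i\nab\cdot(v_if_i)-R_ig'(\rho_i)\tilde w_i\cdot\nab f_i\\
&-\frac{R_i^2}{h_i}\big(v_i+g'(\rho_i)\tilde w_i\big)\cdot q_i .
\end{align*}
By \eqref{eq:smalldrift}, the right side tends to zero in $L^1_tW^{-1,1}_{loc}$. Along a subsequence, $q_i\to q$, $\ep_i\to\ep$, and $\rho_i$ tends uniformly to a constant $a$. By the Aubin--Lions lemma we may also assume that $f_i\to f$ in $L^1_{loc}$. The limit satisfies $|f|\le1$ and solves \eqref{eq:heat}.

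Put $\ell_i'(x)=\ell_i(x)+h_i\ell_f(x/R_i)$. For large $i$, the triple $(\ell_i',Q_{2\vartheta R_i},(1+C_0)h_i)$ is $\La'$-admissible, with $\La'$ independent of $i$. By the choice of $\vartheta$, the proportion of $Q_{2\vartheta R_i}$ on which $|\rho_i-\ell_i'|>\vartheta^{3/2}h_i/2$ tends to zero. Lemma~\ref{lem:DG}, with $\gamma=\vartheta^{3/2}/(2+2C_0)$, gives $|\rho_i-\ell_i'|\le\vartheta^{3/2}h_i$ on $Q_{\vartheta R_i}$ for large $i$. This is a contradiction.
\end{proof}

\begin{cor}\label{cor:eps}
Given $\La$, there is $\delta_1\in(0,1)$ such that the following holds for $R\le\delta_1^2$. Suppose that
\[
\sup_t\|v(t)\|_{L^{4d}(B_{2R})}\le\La,\qquad|\nab\ell|\le\La/2,\qquad2/\La\le\ell(x_0)\le1-2/\La,
\]
and that $|\rho-\ell|\le\delta_1R$ on $Q_{2R}$. Then $1/\La\le\rho\le1-1/\La$ on $Q_R$, and the norms of $\rho$ and $\nab\rho$ in $C^{1/4}(Q_R)$ are bounded in terms of $\La$ and $R$.
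\end{cor}

\begin{proof}
Fix $y=(t,x)\in Q_R$. Apply Lemma~\ref{lem:flat} repeatedly on cylinders centered at $y$, with $R_j=\vartheta^jR$ and $h_j=\vartheta^{3j/2}\delta_1R$. The inequalities $R_j^{3/2}\le h_j\le\delta_0R_j$ hold if $\delta_1\le\delta_0$. The total changes in the slope and in the central value of the affine function are at most $C\delta_1$ and $C\delta_1R$. The other hypotheses therefore persist when $\delta_1$ is small. We conclude that
\[
|\rho(t',x')-\rho(y)-\nab\rho(y)\cdot(x'-x)|\le C_Rr^{3/2}
\]
whenever $|x'-x|<r$, $|t'-t|<r^2$ and $r\le R$. Comparing these expansions at two nearby points gives the H\"older bounds.
\end{proof}

\section{The Mixing Zone}\label{sec:zone}

The notion of regularity that we need must be stable when the subsolution is varied.

\begin{defn}
A pair $(z,y)\in Z\times\Omega$ is {\em regular} if there are an open cylinder $Q\ni y$, an open neighborhood $\mathcal N$ of $z$ in $X$, and an integer $N$, such that every $(\rho',b')\in\mathcal N\cap Z_n$ with $n\ge N$ satisfies
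\begin{equation}\label{eq:regular}
1/N\le\rho'\le1-1/N\ \text{ on }Q,\qquad\|\rho'\|_{C^{1/4}(Q)}+\|\nab\rho'\|_{C^{1/4}(Q)}\le N .
\end{equation}
Let $\cU$ be the set of regular pairs, and let $\cU_z=\{y:(z,y)\in\cU\}$.
\end{defn}

By its definition, $\cU$ is open in $Z\times\Omega$. For each $z\in Z$ choose $F$ as in Proposition~\ref{prop:compact}, and put $J=\rho u+F$.

\begin{prop}[Partial Regularity]\label{prop:partial}
The triple $(\rho,u,J)$ is a continuous function of $(z,y)\in\cU$, with values in $\cO$. For every $z\in Z$, we have $\rho\in\{0,1\}$ and $F=0$ almost everywhere outside $\cU_z$.
\end{prop}

\subsection{Continuity on the regular set}

Near a regular pair, the bounds \eqref{eq:regular} pass to all elements of $Z\cap\mathcal N$. Along their approximating sequences, $\nab\rho_n$ converges uniformly on $Q$. Hence $F=g(\rho)(\bar w-c_0\Sigma(\nab\rho))$ on $Q$, and $(\rho,u,J)\in\cO$.

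We next show that the velocities are equicontinuous. Split $\rho$ by a spatial cutoff and use the Schauder estimate for $T$. This bounds $T\rho(t)$ in $C^{1/2}$ on a smaller ball, uniformly in $t$ and in $z\in Z\cap\mathcal N$. For each $\phi\in L^2$, the functions $t\mapsto\int\rho(t)\phi\,dx$ are equicontinuous as $z$ ranges over $Z$. This follows from the equation when $\phi\in C_c^\infty$, and then for general $\phi$ by density. Thus $T\rho$ is also weakly equicontinuous in time. Together with the spatial bound, this makes it equicontinuous on a smaller cylinder.

The functions $\rho$, $\nab\rho$ and $u$ depend continuously on $z$ as distributions. Equicontinuity upgrades this to local uniform dependence, which proves the first assertion of Proposition~\ref{prop:partial}.

\subsection{The choice of a point}

Fix $z\in Z$. Since $|F|\le Cg(\rho)$, it remains to prove that almost every point of $\{0<\rho<1\}$ lies in $\cU_z$.

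For a function $\phi$ on $\Omega$, extended by zero, let $\cM\phi(y_0)$ be the supremum of $\fint_{Q(R,\tau)}|\phi|$ over $R,\tau\le1$. This is dominated by the composition of the maximal operators in $t$ and in $x$. It is therefore finite almost everywhere when $\phi\in L^p_{loc}(\overline\Omega)$ for some $p>1$. Define also
\[
G(t,x)=\sup_{r\le1}\ \frac1r\fint_{B_r(x)}|\rho(t,x')-\rho(t,x)|\,dx' .
\]
The pointwise Poincar\'e inequality for $BV$ functions \cite[Lemma 3.81]{AFP} gives
\[
G(t,x)\le C\sup_{r\le1}r^{-d}|\nab\rho(t)|(B_r(x))\qquad\text{almost everywhere}.
\]
By the weak type $(1,1)$ inequality and $\rho\in L^1_tBV_{loc}$, it follows that $G^{1/2}\in L^{3/2}_{loc}(\overline\Omega)$.

Consequently, at almost every $y_0$ with $a:=\rho(y_0)\in(0,1)$, the quantities
\[
G(y_0),\qquad\cM(G^{1/2})(y_0),\qquad\cM J(y_0),\qquad\cM(|u|^{4d})(y_0)
\]
are finite. By the differentiation theorem for measures in the parabolic metric, we may also assume that there is $q\in\R^d$ with
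\begin{equation}\label{eq:leb}
R^{-d-2}\Big(|\nab\rho-q\,dy|(Q_R)+\int_{Q_R}|J-J(y_0)|\,dy\Big)\to0\qquad(R\to0).
\end{equation}
Fix such a point. All cylinders below are centered at $y_0$, and constants may depend on $z$ and $y_0$.

We claim that, for small $\tau$ and $R^2\le\tau$,
\begin{equation}\label{eq:half}
\fint_{Q(R,\tau)}|\rho-a|^{1/2}\,dy\le C\tau^{1/4}.
\end{equation}
Let $\rho^r$ be the spatial mollification of $\rho$ at scale $r=\sqrt\tau$. For $(t,x)\in Q(R,\tau)$ we have
\begin{gather*}
|\rho(t,x)-\rho^r(t,x)|\le CrG(t,x),\qquad|\rho^r(t_0,x)-a|\le CrG(y_0),\\
|\rho^r(t,x)-\rho^r(t_0,x)|\le C\tau r^{-1}\cM J(y_0).
\end{gather*}
The last estimate uses $\pr_t\rho=-\nab\cdot J$. Add these inequalities, take square roots and average to obtain \eqref{eq:half}.

\subsection{Decay of the oscillation}

Let $(\rho_n,b_n)$ be any approximating sequence converging to $z$, with drifts $v_n$. Choose $\La\ge4$ so that
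\[
2/\La\le a\le1-2/\La,\qquad\La\ge4+2\cM(|u|^{4d})(y_0)^{1/4d}.
\]
Put $\gamma=1/(2\La)$, and let $\eta$ be given by Lemma~\ref{lem:DG}. For a large constant $B\ge1$ and a small $R_0\le1/B$, define
\[
R_j=2^{-j}R_0,\qquad h_j=\max(4^{-j},BR_j),\qquad\tau_j=R_j(R_j+h_j).
\]
Then $\tau_j\le2h_j^2/B$. By \eqref{eq:half} and Chebyshev's inequality, the proportion of $Q(R_j,\tau_j)$ on which $|\rho-a|\ge\gamma h_j$ is at most $C\gamma^{-1/2}B^{-1/4}$. We fix $B$ so that this is less than $\eta$.

We claim that, for each $j$,
\begin{equation}\label{eq:osc}
|\rho_n-a|\le h_j\ \text{ on }Q(R_j,\tau_j)\qquad\text{for all sufficiently large }n .
\end{equation}
This is trivial for $j=0$, since $h_0=1$. Assume it for $j$. Because $\ep=1/n\to0$ and $v_n\to u$ in $L^{4d}_{loc}$, the triple $(a,Q(R_j,\tau_j),h_j)$ is $\La$-admissible for $\rho_n$ when $n$ is large. The measure hypothesis of Lemma~\ref{lem:DG} also holds for large $n$, since $\rho_n\to\rho$ in measure. That lemma gives
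\[
|\rho_n-a|\le h_j/4\le h_{j+1}\quad\text{on }Q(R_j/2,\tau_j/2)\supset Q(R_{j+1},\tau_{j+1}).
\]
This proves \eqref{eq:osc}. For large $j$ we have $h_j=BR_j$, so that $|\rho-a|\le BR_j$ almost everywhere on $Q_{R_j}$.

\subsection{Flatness at a small scale}

For large $j$, the functions
\[
f_j(t,x)=R_j^{-1}\big(\rho(t_0+R_j^2t,x_0+R_jx)-a\big)-q\cdot x
\]
are bounded by $B+|q|$ on $Q_1$. By \eqref{eq:leb}, the total variation of $\nab f_j$ on $Q_1$ tends to zero, and $\pr_tf_j$ is the divergence of a field which tends to zero in $L^1(Q_1)$.

The second fact shows that a smooth spatial average of $f_j$ has vanishing variation in time. The first fact and the Poincar\'e inequality show that $f_j$ is close in $L^1$ to this average. Hence there are constants $c_j$, with $|c_j|\le B+|q|$, such that $f_j-c_j\to0$ in $L^1(Q_1)$. Set
\[
\ell_j(x)=a+R_jc_j+q\cdot(x-x_0),\qquad h_j'=2(B+|q|)R_j .
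\]

By \eqref{eq:osc}, there is $\La'$ such that $(\ell_j,Q_{R_j},h_j')$ is $\La'$-admissible for $\rho_n$, whenever $j$ is large and $n$ is large depending on $j$. Increase $\La'$ so that $\La'\ge2|q|$, and so that it bounds the $L^\infty_tL^{4d}_x$ norms on unit balls of all the drifts $v_n[z']$, $z'\in X$. Let $\delta_1$ be the corresponding constant in Corollary~\ref{cor:eps}, and define $\gamma'$ by $2\gamma'h_j'=\delta_1R_j/4$. Note that $\gamma'$ does not depend on $j$.

The proportion of $Q_{R_j}$ on which $|\rho-\ell_j|\ge\gamma'h_j'$ tends to zero as $j\to\infty$. We may therefore fix a large $j$, depending only on $z$ and $y_0$, for which Lemma~\ref{lem:DG} applies to $\rho_n$ for all large $n$. It gives
\[
|\rho_n-\ell_j|\le\delta_1R_j/4\quad\text{on }Q_{R_j/2}.
\]
By Corollary~\ref{cor:eps}, the functions $\rho_n$ eventually satisfy \eqref{eq:regular} on $Q=Q_{R_j/4}$, with a constant depending only on $z$ and $y_0$.

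This conclusion holds for every approximating sequence converging to $z$. If $(z,y_0)$ were not regular, we could select such a sequence which violates it for every $n$. Thus $y_0\in\cU_z$, and Proposition~\ref{prop:partial} is proved.\qed

\section{The Construction}\label{sec:construction}

A {\em perturbation} is a function $P=(\Theta,U,\cJ)$ on $Z\times\Omega$, with compact support in $\cU$, which is smooth in $y$, has all its $y$-derivatives jointly continuous, and satisfies
\[
\pr_t\Theta+\nab\cdot\cJ=0,\qquad\nab\cdot U=0 .
\]
In particular $\int\Theta\,dx=0$. For any perturbation, the maps $z\mapsto\Theta$ and $z\mapsto T\Theta-U$ are continuous into $H$.

\begin{lem}[One Step]\label{lem:step}
Let $W=(\bar\rho,\bar u,\bar J):\cU\to\cO$ be continuous. Let $\psi\in C_c(\cU;[0,1])$, let $\cC'\subset H$ be compact, and let $\sigma>0$. There is a perturbation $P$ such that $W+P$ takes values in $\cO$ on $\cU$ and, for every $z\in Z$,
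\begin{gather}
\|\Theta\|_H^2\ge c_d\|\psi g(\bar\rho)\|_H^2-\sigma,\label{eq:gain}\\
|\langle\Theta,f\rangle_H|\le\sigma\quad\text{for all }f\in\cC',\label{eq:weak}\\
\|T\Theta-U\|_{C^{1/2}(\overline\Omega)}\le\sigma .\label{eq:tail}
\end{gather}
The constant $c_d>0$ depends only on $d$.
\end{lem}

We prove this lemma in the next three subsections.

\subsection{The shape of the waves}

Let $W_*=(\rho_*,u_*,J_*)\in\cO$, and write
\[
J_*=\rho_*u_*+g(\rho_*)w,\qquad w=\sum_i\mu_iw_i,\qquad\mu_i>0,\quad\sum_i\mu_i=1 .
\]
Define the wave speed $s=u_*+g'(\rho_*)w$. Given an index $j$, an amplitude $a$ and a phase $\phi$, put
\begin{gather*}
f=a\cos\phi,\qquad U_*=a(w_j\cos\phi-w_j'\sin\phi),\\
\Pi_j(W_*,a,\phi)=\big(f,\ U_*,\ sf+\rho_*U_*-a^2w_j'\sin\phi\cos\phi\big).
\end{gather*}
We claim that
\begin{equation}\label{eq:stay}
W_*+\Pi_j(W_*,a,\phi)\in\cO\qquad\text{whenever }|a|\le\tfrac12g(\rho_*)\mu_j .
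\end{equation}

Indeed, $fU_*=f^2w_j-a^2w_j'\sin\phi\cos\phi$, so the new flux minus the product of the new density and velocity equals
\[
\Gamma w-f^2w_j=\sum_i(\Gamma\mu_i-f^2\delta_{ij})w_i,\qquad\Gamma=g(\rho_*)+g'(\rho_*)f .
\]
The coefficients add up to $\Gamma-f^2=g(\rho_*+f)$. They are all positive, because $\Gamma\ge g(\rho_*)/2$ and $f^2\le g(\rho_*)\mu_j/16$. This proves \eqref{eq:stay}. Observe that the odd part $w_j'$ of the symbol has cancelled.

\subsection{Choosing the amplitudes}

As $W_*$ ranges over $W(\supp\psi)$, the states in \eqref{eq:stay} fill a compact subset of $\cO$. Let $2\delta>0$ be less than its distance to the complement of $\cO$.

Divide $\Omega$ into small congruent boxes $Q$, with centers $y_Q$. By compactness we can take the grid so fine that, whenever $(z,y_Q)\in\supp\psi$, the set $\{z\}\times\overline Q$ lies in a fixed compact subset of $\cU$ and $W(z,\cdot)$ oscillates by at most $\delta$ on $Q$. Only finitely many boxes occur in this way. In each of them choose cutoffs $\chi_{Q,0},\dots,\chi_{Q,d}\in C_c^\infty(Q;[0,1])$ with disjoint supports and
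\[
\int\chi_{Q,j}^2\,dy\ge\frac{|Q|}{2(d+1)} .
\]

Given $z$, $Q$ and $j$ with $\psi(z,y_Q)\ne0$, freeze $W_*=W(z,y_Q)$ and set
\[
a(y)=\tfrac12\psi(z,y_Q)\,g(\rho_*)\,\mu_j\,\chi_{Q,j}(y),\qquad\phi(y)=\la\,\xi_j\cdot(x-ts),
\]
where $\la$ is a large integer. For $\nu\perp\xi_j$, the expression
\[
\cD_\nu[h]=\frac{(\xi_j\cdot\nab h)\,\nu-(\nu\cdot\nab h)\,\xi_j}{\la|\xi_j|^2}
\]
is divergence free for every function $h$. Both $w_j$ and $w_j'$ are perpendicular to $\xi_j$, so we may define
\begin{align*}
\Phi&=-(\la|\xi_j|)^{-2}a\cos\phi,\\
\Theta&=\Delta\Phi,\\
U&=\cD_{w_j}[a\sin\phi]+\cD_{w_j'}[a\cos\phi],\\
\cJ&=s\,\Theta-\nab(\pr_t+s\cdot\nab)\Phi+\rho_*U+\tfrac14\cD_{w_j'}[a^2\cos2\phi].
\end{align*}
These fields satisfy $\pr_t\Theta+\nab\cdot\cJ=0$ and $\nab\cdot U=0$ exactly. When $\psi(z,y_Q)=0$ we take them to be zero.

Let $P$ be their sum over $Q$ and $j$. The frozen quantities are continuous in $z$ on the compact set where $(z,y_Q)\in\supp\psi$, and the amplitude contains the factor $\psi(z,y_Q)$. Hence $P$ is a perturbation.

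\subsection{Estimates for the waves}

All error bounds in this subsection are uniform in $z$. Since $(\pr_t+s\cdot\nab)\phi=0$, we have
\[
P=\Pi_j(W_*,a,\phi)+O(\la^{-1})\qquad\text{on }\supp\chi_{Q,j}.
\]
By \eqref{eq:stay} and the choice of the grid, $W+P$ takes values in $\cO$ once $\la$ is large.

As $\la\to\infty$, the quantity $\|\Theta\|_H^2$ converges to $\frac12\sum_{Q,j}\int a^2\omega\,dy$. Since $\sum_j\mu_j^2\ge1/(d+1)$, this limit is at least
\[
c_d\sum_Q|Q|\,\big(\psi^2g(\bar\rho)^2\omega\big)(z,y_Q).
\]
This is a Riemann sum of a continuous function with compact support in $Z\times\Omega$. We obtain \eqref{eq:gain} by taking the grid fine enough, and then $\la$ large.

The function $\Theta$ is bounded, has support in a fixed compact set, and is the Laplacian of a function of size $O(\la^{-2})$. It therefore tends weakly to zero in $H$, uniformly in $z$. This gives \eqref{eq:weak} for large $\la$.

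For \eqref{eq:tail} we use the linear phase case of the Microlocal Lemma of \cite{IV}, which can be checked directly. The symbol is bounded, homogeneous and Lipschitz near $\xi_j$, so
\[
|m(\la\xi_j+\kappa)-m(\xi_j)|\le C|\kappa|/\la\qquad\text{for all }\kappa .
\]
The Fourier transform of $a$ in $x$ decays rapidly. Therefore
\[
T[ae^{i\phi}]=e^{i\phi}\big(m(\xi_j)a+r\big),\qquad|r|+|\nab_{t,x}r|\le C/\la\ \text{ on }\overline\Omega .
\]
The differences $\Theta-\Re(ae^{i\phi})$ and $U-\Re(m(\xi_j)ae^{i\phi})$ are also real parts of waves with phase $\phi$, and their amplitudes are $O(\la^{-1})$ in every $C^N$ norm. Thus $T\Theta-U$ is $O(\la^{-1})$ in $C^0(\overline\Omega)$ and $O(1)$ in $C^1(\overline\Omega)$. By interpolation it is $O(\la^{-1/2})$ in $C^{1/2}(\overline\Omega)$. This completes the proof of Lemma~\ref{lem:step}.\qed

\subsection{Proof of the Main Lemma}

The space $\cU$ is locally compact and $\sigma$-compact, so there are $\psi_k\in C_c(\cU;[0,1])$ converging pointwise to $1$. Start from $W_0=(\rho,u,J)$, which by Proposition~\ref{prop:partial} is a continuous map from $\cU$ to $\cO$. Suppose that $W_k=(\rho_k,u_k,J_k)$ has been constructed. Apply Lemma~\ref{lem:step} with $\psi=\psi_k$, $\sigma=2^{-k-1}$ and
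\[
\cC'=\cC\cup\{\rho_k(z):z\in Z\}\cup\{\rho_k(z)-\rho_i(z):z\in Z,\ i\le k\}.
\]
This set is compact, since each $\rho_i$ is a continuous map from $Z$ to $H$. Call the resulting perturbation $P_k=(\Theta_k,U_k,\cJ_k)$, and let $W_{k+1}=W_k+P_k$. Define
\[
\beta(z)=\sum_{k\ge0}(T\Theta_k-U_k).
\]
By \eqref{eq:tail}, the series converges uniformly in $z$ and defines a continuous map $\beta:Z\to\cB$.

Now fix $z$. Each $\rho_k$ belongs to $\cA$, and $\pr_t\rho_k+\nab\cdot J_k=0$ holds with datum $\theta_0$. Moreover,
\begin{equation}\label{eq:stagek}
|J_k-\rho_ku_k|\le Cg(\rho_k),\qquad u_k=T\rho_k+b-\sum_{l<k}(T\Theta_l-U_l).
\end{equation}
From \eqref{eq:weak} we obtain, for $i\le k$,
\begin{align*}
\|\rho_{k+1}\|_H^2&\ge\|\rho_k\|_H^2+\|\Theta_k\|_H^2-2^{-k},\\
\|\rho_{k+1}-\rho_i\|_H^2&\le\|\rho_k-\rho_i\|_H^2+\|\Theta_k\|_H^2+2^{-k}.
\end{align*}
Since $\cA$ is bounded, the first inequality gives $\sum_k\|\Theta_k\|_H^2<\infty$. The second then shows that $\rho_k$ converges in $H$ to some $\theta\in\cA$.

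By \eqref{eq:gain}, $\|\psi_kg(\rho_k)\|_H\to0$, so $g(\theta)=0$ almost everywhere in $\cU_z$. Outside $\cU_z$ we have $\theta=\rho$, and $g(\rho)=0$ almost everywhere there by Proposition~\ref{prop:partial}. Hence $\theta\in\{0,1\}$ almost everywhere.

It now follows from \eqref{eq:stagek} and \eqref{eq:T} that $J_k\to\theta\,(T\theta+b-\beta(z))$ in $L^1_{loc}(\overline\Omega)$. This proves \eqref{eq:mainlemma}. Finally, summing \eqref{eq:weak} gives $|\langle\theta-\rho,f\rangle_H|\le1$ for $f\in\cC$.\qed

\section{Proof of the Main Theorems}\label{sec:proof}

The statement that we prove directly is the following.

\begin{thm}\label{thm:general}
Assume \eqref{eq:span}, and let $\theta_0\in L^1(\D)$ satisfy $0\le\theta_0\le1$. Then \eqref{eq:AS} has a weak solution on $[0,\infty)\times\D$ with $\theta\in\{0,1\}$ almost everywhere. If $\theta_0$ is not constant, then for every $\delta>0$ there are infinitely many such solutions which are distinct on $(0,\delta)\times\D$.
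\end{thm}

\subsection{Cancelling the nonlocal error}

The data $\theta_0\equiv0$ and $\theta_0\equiv1$ are stationary, so we exclude them. Let $\beta:Z\to\cB$ be given by Lemma~\ref{lem:main}. By Dugundji's theorem \cite{Dug}, a continuous map from a closed subset of a metric space into a convex subset of a normed space extends continuously to the whole space, with values in the same convex set. Extend $\beta$ in this way to $\tilde\beta:X\to\cB$.

For each $n$, the map
\[
X\ni z\longmapsto\big(S_n(z),\tilde\beta(z)\big)\in X
\]
is continuous and has precompact image, by Lemma~\ref{lem:solve}. Schauder's theorem provides a fixed point $z_n=(\rho_n,b_n)$. Thus $z_n\in Z_n$ and $b_n=\tilde\beta(z_n)$. By Proposition~\ref{prop:compact}, a subsequence converges to some $z=(\rho,b)\in Z$. The continuity of $\tilde\beta$ gives
\[
b=\beta(z).
\]
For this $z$, equation \eqref{eq:mainlemma} is \eqref{eq:AS} on $(0,1)\times\D$.

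Since $\theta\,T\theta\in L^\infty_tL^1_x$, the integral of $\theta$ is conserved. The function $\theta(1)$ is again integrable, with values in $[0,1]$. We repeat the construction on $[1,2]$, $[2,3]$, and so on. The pieces join to a global weak solution, by weak continuity in time.

\subsection{Nonuniqueness}

Suppose that $\theta_0$ is not constant, and let $\delta\le1$. Since $K$ is open, we can choose $\bar w\in K$ in Section~\ref{sec:outline} so that $\bar w\cdot\nab\theta_0\ne0$. This distribution cannot be nonnegative. On $\T^d$ its integral is zero, and on $\R^d$ its pairing with a cutoff at scale $R$ tends to zero as $R\to\infty$. By Proposition~\ref{prop:compact}, there is no $(\rho,b)\in Z$ for which $\rho\in\{0,1\}$ almost everywhere in $(0,\delta)\times\D$.

Let $\theta_1,\dots,\theta_N$ be any functions on $\Omega$ with values in $\{0,1\}$. By the compactness of $Z$,
\[
\mu=\min_i\ \min_{(\rho,b)\in Z}\ \|(\theta_i-\rho)1_{\{t<\delta\}}\|_H^2>0 .
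\]
Carry out the construction above with the compact set
\[
\cC=\big\{2\mu^{-1}(\theta_i-\rho)1_{\{t<\delta\}}:\ 1\le i\le N,\ (\rho,b)\in Z\big\}.
\]
If the resulting solution $\theta$ agreed with some $\theta_i$ for $t<\delta$, then $\langle\theta-\rho,f\rangle_H\ge2$ would hold for some $f\in\cC$, contrary to Lemma~\ref{lem:main}. No finite list therefore exhausts the solutions on $(0,\delta)$. This completes the proof of Theorem~\ref{thm:general}.\qed

\subsection{Proof of Theorems \ref{thm:main}, \ref{thm:nonunique} and Corollary \ref{cor:bounded}}

Apply Theorem~\ref{thm:general} with $\theta_0=1_E$. Conservation of the integral gives $|E_t|=|E|$. For every continuous $f$ we have $f(\theta)=f(0)+(f(1)-f(0))\theta$ almost everywhere, so $\theta$ is renormalized. If $\theta(t_0)$ is the indicator function of a set $E'$, then
\[
\|\theta(t)-\theta(t_0)\|_{L^1}=2|E'|-2\int_{E'}\theta(t)\,dx\longrightarrow0\qquad(t\to t_0)
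\]
by weak continuity. Since $0\le\theta\le1$, the same convergence holds in $L^p$ for $p<\infty$. This proves Theorem~\ref{thm:main}, and Theorem~\ref{thm:nonunique} follows from the last assertion of Theorem~\ref{thm:general}.

If $\theta$ is a solution, then so is $A+B\theta(Bt,x)$ for $B>0$, where $A$ is arbitrary on $\T^d$ and $A=0$ on $\R^d$. This reduces Corollary~\ref{cor:bounded} to Theorem~\ref{thm:general}, the case of a constant datum being trivial.\qed

\section{Concluding Discussion}\label{sec:conclusion}

The even part of the multiplier was known to destroy the weak continuity of the nonlinearity \cite{IV}. The results above show that it also supplies an existence theory. Wherever two phases are finely mixed, the equation permits a flux which can be used to regularize their coarse-grained density. This suffices to continue any patch for all time with all of its $L^p$ norms conserved, whether or not the constitutive law is local.

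Our argument depends on the gap between the two values of $\theta$, and it leaves several questions open.
\begin{enumerate}
\item Does every bounded datum have a global weak solution which conserves, or does not increase, all the $L^p$ norms? The recent blowup results for IPM \cite{Dai,Zhe} make this question relevant even for smooth data.
\item Can the solutions of Theorem~\ref{thm:main} be chosen to be patches at every time, and hence strongly continuous throughout?
\item Does Theorem~\ref{thm:main} hold for SQG? In that case the simplex $K$ collapses to a point, and our method gives no information.
\item Does it hold for the magneto-geostrophic equation, whose symbol is even but unbounded?
\end{enumerate}

\end{document}
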